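\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}
\title{Global weak solutions of the three-dimensional two-phase Navier--Stokes equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global weak solutions for two immiscible viscous fluids of equal density with surface tension on $\T$, from smooth data of arbitrary size. The capillary force is the first variation of the area of the actual interface, so there is no varifold defect. The energy inequality holds up to an arbitrarily small error. For a dense set of data we also obtain infinitely many solutions that satisfy it exactly. The proof is a convex integration scheme in which flows with 2D intermittency create thin films at almost no viscous cost, and a temporal corrector absorbs the unbalanced tension of these films.
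\end{abstract}
\textbf{Keywords:} Two-Phase Flow; Surface Tension; Convex Integration; Weak Solution

\section{Introduction}

Two immiscible incompressible fluids filling $\T=\mathbb{R}^3/\mathbb{Z}^3$ and separated by an interface with surface tension obey
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_tv+\dv(v\otimes v)-\dv(2\nu(\chi)Dv)+\nabla p=\dv\big((\Id-n\otimes n)|\nabla\chi|\big),\\
&\partial_t\chi+v\cdot\nabla\chi=0,\\
&\dv v=0.
\end{aligned}
\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the indicator function $\chi$ of the first fluid. We write $Dv=\frac12(\nabla v+\nabla v^T)$, $n=\nabla\chi/|\nabla\chi|$ and $\nu(\chi)=\nu_+\chi+\nu_-(1-\chi)$, with constants $\nu_\pm>0$. Both densities and the surface tension coefficient equal one. With $\Per\chi=|\nabla\chi|(\T)$, the energy and the dissipation are
\[
\mathcal E(t)=\frac12\|v(t)\|_{L^2}^2+\Per\chi(t),\qquad
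\mathcal D(t_1,t_2)=\int_{t_1}^{t_2}\!\!\int_{\T}2\nu(\chi)|Dv|^2\,dx\,dt .
\]

\begin{defn}\label{def}
Let $I$ be an interval, let $v\in C(I;L^2)\cap L^2_{loc}(I;H^1)$ be divergence free, and let $\chi\in C(I;L^1)\cap L^\infty_{loc}(I;BV(\T;\{0,1\}))$. We call $(v,\chi)$ a weak solution of \eqref{NS} if
\begin{align*}
\Big[\int v\cdot\varphi\,dx\Big]_{t_1}^{t_2}
&=\int_{t_1}^{t_2}\!\!\int v\cdot\partial_t\varphi+(v\otimes v-2\nu(\chi)Dv):\nabla\varphi\,dx\,dt
-\int_{t_1}^{t_2}\!\!\int(\Id-n\otimes n):\nabla\varphi\,d|\nabla\chi|\,dt,\\
\Big[\int\chi\psi\,dx\Big]_{t_1}^{t_2}&=\int_{t_1}^{t_2}\!\!\int\chi(\partial_t\psi+v\cdot\nabla\psi)\,dx\,dt
\end{align*}
for all $t_1<t_2$ in $I$, all smooth divergence free $\varphi$ and all smooth $\psi$.
\end{defn}

We first recall what is known. Strong solutions exist for a short time, and globally near stable equilibria \cite{PS,KPW}. Without surface tension, global weak solutions were obtained by Nouri and Poupaud \cite{NP}. With surface tension, the energy bounds the area of approximate interfaces, but area can be lost in the limit through oscillation or through the cancellation of nearby sheets. The capillary term then cannot be identified. Plotnikov \cite{Pl}, for planar non-Newtonian fluids, and Abels \cite{Ab}, in a setting that includes three-dimensional Newtonian fluids, therefore constructed \emph{varifold solutions}. In these, the force is the first variation of an auxiliary varifold, which need not be the one defined by $\chi$. Fischer and Hensel \cite{FH} proved weak--strong uniqueness for varifold solutions satisfying the energy inequality. More is known when the transport equation is changed by a diffusive term \cite{AR,LT}. For \eqref{NS} itself, the existence of weak solutions was left open in \cite{Ab}; see also the survey \cite{AG}. As far as we know, it has remained open for large smooth data, even if $\nu_+=\nu_-$ and no energy inequality is required.

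A \emph{smooth set} will mean an open subset of $\T$ with nonempty smooth boundary that lies locally on one side of its boundary. Our main results are the following.

\begin{thm}\label{thm1}
Let $v_0$ be smooth and divergence free, let $\Omega_0$ be a smooth set, and let $\varepsilon>0$. There are infinitely many weak solutions of \eqref{NS} on $[0,\infty)$ with initial data $(v_0,1_{\Omega_0})$ such that $v\in C([0,\infty);H^1)$, the function $t\mapsto\Per\chi(t)$ is continuous, and
\begin{equation}\label{almost}
\mathcal E(t)+\mathcal D(0,t)\le\mathcal E(0)+\varepsilon+h(t)\qquad\text{for all }t\ge0 .
\end{equation}
Here $\|h\|_{L^2(0,\infty)}\le\varepsilon$, and $h\equiv0$ if $\nu_+=\nu_-$.
\end{thm}

\begin{thm}\label{thm2}
For $v_0,\Omega_0,\varepsilon$ as above, there are data $(v_0',\chi_0')\in H^1\times BV$ with
\[
\|v_0'-v_0\|_{H^1}+\|\chi_0'-1_{\Omega_0}\|_{L^1}\le\varepsilon
\]
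that admit infinitely many weak solutions on $[0,\infty)$ satisfying $\mathcal E(t)+\mathcal D(0,t)\le\mathcal E(0)$ for all $t\ge0$.
\end{thm}

Both theorems rest on an h-principle. For a Borel subset $\Sigma$ of a smooth surface, define its capillary force by
\[
\langle F(\Sigma),\varphi\rangle=-\int_\Sigma(\Id-n\otimes n):\nabla\varphi\,d\Ha .
\]
A \emph{smooth pair} $(u,\Omega)$ on a compact interval $I$ consists of a divergence free field $u\in C^\infty(I\times\T)$ whose spatial mean is constant in time, and smooth sets $\Omega(t)$ transported by the flow of $u$. Its \emph{residual} is
\begin{equation}\label{res}
r=\partial_tu+\dv\big(u\otimes u-2\nu(1_\Omega)Du\big)-F(\partial\Omega).
\end{equation}
We measure forces in the seminorm
\[
\|f\|_*=\sup_{\varphi\in\mathcal T}\langle f,\varphi\rangle,\qquad
\mathcal T=\Big\{\varphi\in C^\infty(\T;\mathbb R^3):\ \dv\varphi=0,\ \int\varphi\,dx=0,\ \|D\varphi\|_{L^\infty}\le1\Big\}.
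\]

\begin{thm}\label{thm3}
There is an absolute constant $M$ with the following property. For every smooth pair $(u,\Omega)$ on $I$ and every $\varepsilon>0$, there is a weak solution $(v,\chi)$ on $I$ that equals $(u,1_\Omega)$ at both endpoints of $I$ and satisfies, for all $t\in I$,
\begin{align}
&\|v(t)-u(t)\|_{H^1}+\|\chi(t)-1_{\Omega(t)}\|_{L^1}\le\varepsilon,\label{h1}\\
&\Per\chi(t)\le\Ha(\partial\Omega(t))+M\|r(t)\|_*+\varepsilon.\label{h2}
\end{align}
Moreover $v\in C(I;H^1)$ and $t\mapsto\Per\chi(t)$ is continuous.
\end{thm}

\begin{rem}
We do not prove the exact energy inequality for prescribed data. In view of \cite{FH}, one expects it to rule out our perturbations as long as a strong solution exists. The perimeter of $\chi_0'$ in Theorem \ref{thm2} may be large. We do not treat unequal densities, prescribed rough data, or two dimensions. For the Euler equations, existence by convex integration is due to Wiedemann \cite{Wi}, and admissible solutions for all data were obtained only recently \cite{DW}.
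\end{rem}

A related scheme is that of Chen and Liu \cite{CL} for hypoviscous elastodynamics, another system in which the stress is generated by a transported geometric quantity. They concentrate their building blocks in two directions to make the dissipation small. The resulting stresses are not divergence free, and temporal correctors cancel the imbalance. Both parts of this idea have analogues here, with different purposes.

Since a line has zero $H^1$ capacity in three dimensions, a flow concentrated around a segment can pull a long thin finger out of the interface at a negligible cost in dissipation and area. A second flow, also concentrated in two directions, flattens the end of the finger into a tile. Many tiles together form a film of prescribed position and orientation. These films take over the role usually played by the quadratic term $w\otimes w$. However, the tension of a film is fixed and cannot be multiplied by a small amplitude. To produce a small stress we must use small films, whose edges exert unbalanced forces. We therefore create and remove films in a rapid cycle, so that their force cancels the residual on average in time. A temporal corrector absorbs the fluctuation.

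Several other ideas are borrowed. Temporal correctors go back to Buckmaster and Vicol \cite{BV}, and the cancellation of a stress on time average appears in \cite{ChL,BCK}. The fingers are drawn by concentrated Mikado flows \cite{DS,MS} with the classical logarithmic cutoff as profile. Perturbing by volume-preserving maps, so that the transport equation stays exact, was done for ideal MHD in \cite{EPP,GS}. The passage to the limit is a form of the controlled convergence argument of \cite{MSv}. The data in Theorem \ref{thm2} are taken from a time slice, in the spirit of \cite{DLS}.

Section \ref{scheme} states the iteration, deduces the theorems and constructs the films. The perturbation is defined in Section \ref{pert}, and the new residual is estimated in Section \ref{stress}. Section \ref{start} provides the approximate solution from which the iteration starts.

\paragraph{Notations:} All norms are spatial unless stated otherwise. The total mass of a measure $f$ is $|f|(\T)$, and $\mathbb P$ is the Leray projector. The time-one map of an autonomous field $\xi$ is $\exp\xi$. For a diffeomorphism $X$ we put $X_*w=(\nabla X\,w)\circ X^{-1}$. All our diffeomorphisms have the form $\id+{}$periodic. If such an $X$ preserves volume and $\dv w=0$, then $X_*w$ is divergence free. It has the same mean as $w$, because $\int w\cdot\nabla(X-\id)\,dx=0$.

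\section{Convex Integration Scheme}\label{scheme}

A \emph{pair} is a continuous concatenation of smooth pairs, finitely many on each bounded time interval. At a junction, statements about the residual refer to both one-sided values. The transport equation holds exactly for a pair, and $r(t)$ has zero mean. Hence the first identity of Definition \ref{def} holds with an error of at most $\int\|r\|_*\|D\varphi\|_{L^\infty}dt$.

\begin{lem}\label{norm}
\begin{enumerate}
\item[(i)] We have $\|\nabla p\|_*=0$, $\|f\|_*\le C|f|(\T)$ and $\|F(\Sigma)\|_*\le\Ha(\Sigma)$. For symmetric $A$ we have $\|\dv A\|_*\le\|A\|_{L^1}$.
\item[(ii)] If measures $f_k$ have bounded mass and tend to zero as distributions, then $\|f_k\|_*\to0$.
\item[(iii)] Let $P$ be a compact rectangle or a closed surface. Let $g_k,g_k':P\to\T$ be smooth embeddings, bounded in $C^2$, with uniformly nondegenerate differentials. If $g_k-g_k'\to0$ in $C^1$, then $\|F(g_kP)-F(g_k'P)\|_*\to0$.
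\end{enumerate}
\end{lem}

\begin{proof}
For $\varphi\in\mathcal T$ we have $\Delta\varphi=2\dv D\varphi$. By the Calder\'on--Zygmund inequality, $\mathcal T$ is bounded in $W^{1,6}$, hence precompact in $C^0$. This gives (ii) and the bound by the mass. The rest of (i) follows from the definitions and from
\begin{equation}\label{Fn}
\langle F(\Sigma),\varphi\rangle=\int_\Sigma n\otimes n:D\varphi\,d\Ha\qquad(\dv\varphi=0).
\end{equation}
In (iii), the first variation formula represents each force by the mean curvature on the surface and the unit conormal on its boundary. The forces therefore have bounded mass. Their difference tends to zero as a distribution by the $C^1$ convergence, so (ii) applies.
\end{proof}

For a smooth pair, $r(t)$ is a measure of bounded mass that depends continuously on $t$ as a distribution. By (ii), it is continuous for $\|\cdot\|_*$.

Pairs can be deformed as follows. Let $\xi(t)$ be divergence free with zero mean, smooth in space, and $C^1$ and piecewise smooth in time. Put $\Psi_t=\exp\xi(t)$ and
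\begin{equation}\label{conj}
u^\xi=\partial_t\Psi_t\circ\Psi_t^{-1}+(\Psi_t)_*u,\qquad\Omega^\xi(t)=\Psi_t\Omega(t).
\end{equation}
If $X_t$ is the flow of $u$, then $\Psi_t\circ X_t$ has velocity $u^\xi$. Also $\int(\Psi_t-\id)\,dx=\int\xi(t)\,dx=0$, so $u^\xi$ and $u$ have the same mean. Thus $(u^\xi,\Omega^\xi)$ is a pair.

\begin{prop}[Main Iteration]\label{iter}
There is an absolute constant $M$ such that the following holds. Let $(u,\Omega)$ be a pair on a compact interval $I$ with $\|r\|_*\le\delta$ on $I$, and let $\varepsilon>0$. Then there is a pair $(\tilde u,\tilde\Omega)$, equal to $(u,\Omega)$ at both endpoints of $I$, such that throughout $I$
\begin{align}
&\|\tilde u-u\|_{H^1}+|\tilde\Omega\triangle\Omega|\le\varepsilon,\label{it1}\\
&\Ha(\partial\tilde\Omega)\le\Ha(\partial\Omega)+M\delta+\varepsilon,\label{it2}\\
&\|\tilde r\|_*\le\varepsilon.\label{it3}
\end{align}
\end{prop}

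\begin{prop}[Starting Pair]\label{startprop}
For $v_0,\Omega_0,\varepsilon$ as in Theorem \ref{thm1}, there is a pair on $[0,\infty)$ with initial value $(v_0,\Omega_0)$ such that, for all $t\ge0$,
\[
\mathcal E(t)+\mathcal D(0,t)\le\mathcal E(0)+\varepsilon,\qquad\|r(t)\|_*\le\varepsilon+h(t).
\]
Here $\|h\|_{L^2(0,\infty)}\le\varepsilon$, and $h\equiv0$ if $\nu_+=\nu_-$.
\end{prop}

\subsection{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm3}]
Weak solutions with matching endpoint values can be concatenated. We may thus subdivide $I$ and assume that $\|r\|_*$ oscillates by at most $\varepsilon/(2M)$. Starting from $(u_0,\Omega_0)=(u,\Omega)$ and $\delta=\max_I\|r\|_*$, apply Proposition \ref{iter} repeatedly with tolerances $\varepsilon_1,\varepsilon_2,\dots$. This gives pairs $(u_q,\Omega_q)$. Put $\chi_q=1_{\Omega_q}$.

Once $\chi_q$ is known, there is $\lambda_q>0$ such that, for all $t\in I$ and all indicator functions $\chi'$,
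\begin{equation}\label{lsc}
\|\chi'-\chi_q(t)\|_{L^1}\le\lambda_q\quad\Longrightarrow\quad\Per\chi'\ge\Per\chi_q(t)-2^{-q}.
\end{equation}
Indeed, $I$ is compact and both $\chi_q(t)\in L^1$ and $\Per\chi_q(t)$ are continuous in $t$. A sequence of counterexamples would therefore contradict the lower semicontinuity of the perimeter. We choose the tolerances inductively so that
\[
\varepsilon_j\le\frac{2^{-j}\varepsilon}{2(M+1)},\qquad\varepsilon_j\le2^{q-j}\lambda_q\quad\text{for all }q<j.
\]
By \eqref{it1}, $u_q\to v$ in $C(I;H^1)$ and $\chi_q\to\chi$ in $C(I;L^1)$, and \eqref{h1} holds. Lower semicontinuity and \eqref{it2} give \eqref{h2}. Together with \eqref{lsc} they also give, for $q\ge1$,
\[
-2^{-q}\le\Per\chi(t)-\Per\chi_q(t)\le(M+1)\sum_{j\ge q}\varepsilon_j .
\]
So the perimeters converge uniformly in time, and $\Per\chi$ is continuous.

Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} states that if vector measures $\mu_q$ converge weakly-$*$ to $\mu$ and their total masses converge to that of $\mu$, then $\int G(x,\mu_q/|\mu_q|)\,d|\mu_q|\to\int G(x,\mu/|\mu|)\,d|\mu|$ for all bounded continuous $G$. Applied to $\nabla\chi_q(t)$, it shows that the capillary terms converge for each $t$. They are uniformly bounded, so their time integrals converge. All other terms converge by the strong convergence above, and the residuals tend to zero by \eqref{it3}. Hence $(v,\chi)$ is a weak solution.
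\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take the pair $(u,\Omega)$ of Proposition \ref{startprop} with tolerance $\varepsilon/(2M+2)$. Split $[0,\infty)$ into a locally finite family of compact intervals on which it is smooth. Apply Theorem \ref{thm3} on each interval and concatenate. By \eqref{h1}, the tolerances can be chosen so that the changes of the kinetic energy and of the total dissipation are as small as we like, uniformly in $t$. Then \eqref{h2} gives \eqref{almost}, with $h$ replaced by $Mh$.

Now fix a nonzero smooth divergence free field $\xi(t,x)$ with zero mean, supported in time inside the first interval $I_1$. As $c\to0$, the energy, dissipation and residual of $(u^{c\xi},\Omega^{c\xi})$ converge uniformly to those of $(u,\Omega)$, by Lemma \ref{norm}. The preceding argument therefore applies for all small $c$. So each $u^{c\xi}$ is a limit in $C(I_1;H^1)$ of velocities of solutions with the required properties. The fields $u^{c\xi}$ are distinct for small $c$, since their flows are. A finite set is closed, so there are infinitely many such solutions.
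\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\bar v$ be the mean of $v_0$. Take a smooth $\vartheta$ with $\vartheta(0)=1$ and $\vartheta=0$ on $[1,\infty)$, and transport $\Omega_0$ by $\bar v+\vartheta(t)(v_0-\bar v)$. This pair is a rigid translation for $t\ge1$. Its energy, total dissipation and residual are therefore bounded on $[0,\infty)$. The previous proof gives a constant $B$ and infinitely many weak solutions with data $(v_0,1_{\Omega_0})$ and $\sup_t(\mathcal E(t)+\mathcal D(0,t))\le B$.

We attach a common past to these solutions. Fix a smooth divergence free $\xi(x)\ne0$ with zero mean and $\|\xi\|_{H^1}\le\varepsilon/4$. On $[-T,0]$ consider the smooth pair with $u=v_0+(t/T)\xi$ and $\Omega(0)=\Omega_0$. For small $T$ we have $|\Omega(t)\triangle\Omega_0|\le\varepsilon/4$. Let $(v,\chi)$ be given by Theorem \ref{thm3} with tolerance $\varepsilon/2$. Testing its momentum equation with $\xi$ yields
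\[
\|\xi\|_{L^2}^2\le CT\Big(1+\max_{[-T,0]}\Per\chi\Big),
\]
with $C$ independent of $T$. For small $T$ we thus have $\max\Per\chi>B+1$ and $\mathcal D(-T,0)\le1$.

Let $t_0$ maximize $\mathcal E(t)+\mathcal D(-T,t)$ on $[-T,0]$. For each of the continuations above, $t_0$ is also a maximum point on $[-T,\infty)$. Take $(v_0',\chi_0')=(v,\chi)(t_0)$ and shift time.
\end{proof}

\subsection{Geometric Lemma}

We call a flat closed square in $\T$ \emph{admissible} if its side length is at most $1/4$ and one of its sides has a direction with rationally independent coordinates. The next lemma writes a force as an average of forces of squares. The factor $2$ accounts for the two faces of a film.

\begin{lem}\label{geom}
There is an absolute constant $M_0$ such that the following holds. Let $f$ be a finite vector measure with $\|f\|_*\le\delta$, and let $\eta>0$. Then there are $\rho>0$ with $\rho^2\le\eta$, and finite lists $\mathcal S_1,\dots,\mathcal S_m$ of admissible squares of side $\rho$, possibly with repetitions, such that
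\[
2\rho^2\,\#\mathcal S_i\le M_0\delta+2\eta\quad\text{for each }i,\qquad
\Big\|f-\frac1m\sum_{i=1}^m\sum_{S\in\mathcal S_i}2F(S)\Big\|_*\le\eta .
\]
\end{lem}

\begin{proof}
By the Hahn--Banach and Riesz theorems, there is a symmetric matrix measure $R$ of mass at most $\delta$ with $\langle f,\varphi\rangle=\int D\varphi:dR$ for $\varphi\in\mathcal T$. The mollifications of $f$ converge to $f$ by Lemma \ref{norm}(ii). We may therefore assume that $R$ is smooth.

Let $n_1,\dots,n_9$ be the vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, $i<j$, formed from an orthonormal basis. Choose the basis so that none of them is parallel to a nonzero integer vector. Then all but countably many directions in each plane $n_k^\perp$ have rationally independent coordinates. The matrices $n_k\otimes n_k$ span the symmetric matrices, and their sum is $3\,\Id$. Expanding $R$ linearly and adding $C|R|$ to each coefficient, we get
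\[
R=\sum_{k=1}^9a_k\,n_k\otimes n_k+a_0\Id,\qquad a_k\ge0\ \ (k\ge1),\qquad\sum_{k=1}^9a_k\le M_0|R|,
\]
with continuous coefficients.

Fix an admissible orientation in each plane. Let $S_k(y)$ be the square with that orientation, side $\rho$ and center $y$. By \eqref{Fn}, the force $\rho^{-2}\int a_k(y)F(S_k(y))\,dy$ acts on $\mathcal T$ as $\varphi\mapsto\int a_k^\rho\,n_k\otimes n_k:D\varphi\,dx$, where $a_k^\rho(x)$ is the average of $a_k$ on $S_k(x)$. The sum of these nine forces thus tends to $f$ as $\rho\to0$. Fix a small $\rho$.

The maps $y\mapsto F(S_k(y))$ are continuous by Lemma \ref{norm}(iii). Riemann sums then give squares $S_j$ and rational numbers $c_j\ge0$ with
\[
\Big\|f-\sum_j2c_jF(S_j)\Big\|_*\le\eta,\qquad2\rho^2\sum_jc_j\le M_0\delta .
\]
Let $m$ be a common denominator of the $c_j$. Take $mc_j$ copies of each $S_j$, and distribute them among $m$ lists with at most $1+\sum_jc_j$ entries each.
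\end{proof}

\subsection{Intermittent Flow}

The films will be carried by a background flow, so we need a notion of closeness that survives a change of variables. Let $\mathcal X$ be the set of smooth maps $X$ with $\|X-\id\|_{C^2}\le1/4$. For a finite formal sum $U=\sum c_j[\Sigma_j]$ of pieces of surfaces, set
\[
F_X(U)=\sum_jc_jF(X\Sigma_j),\qquad F(U)=F_{\id}(U),\qquad\tn{U}=\sup_{X\in\mathcal X}\|F_X(U)\|_* .
\]
A map in $\mathcal X$ is a diffeomorphism that multiplies areas by at most $2$. Two smooth surfaces have the same tangent plane at almost every point of their intersection. Hence
\begin{equation}\label{tv}
\tn{[\Sigma]-[\Sigma']}\le2\Ha(\Sigma\triangle\Sigma').
\end{equation}
By Lemma \ref{norm}(iii), for embeddings of a rectangle $P$,
\begin{equation}\label{cont}
g_k\to g\ \text{ in }C^2\quad\Longrightarrow\quad\tn{[g_kP]-[gP]}\to0 .
\end{equation}

An \emph{isotopy} will mean the flow $(\Phi_s)_{0\le s\le1}$, with $\Phi_0=\id$, of a smooth divergence free field $w_s$ of zero mean that vanishes for $s$ near $0$ and $1$. Its \emph{size} is
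\[
\sup_s\big(\|w_s\|_{H^1}+\|\partial_sw_s\|_{L^1}\big)+\Big|\bigcup_s\operatorname{supp}w_s\Big| .
\]

\begin{lem}[Creation of a film]\label{film}
Let $\Gamma$ be the boundary of a smooth set, $S$ an admissible square and $\varepsilon>0$. There is an isotopy of size at most $\varepsilon$ such that
\begin{align}
&\Ha(\Phi_s\Gamma\triangle\Gamma)\le2\Ha(S)+\varepsilon\quad\text{for all }s\in[0,1],\label{f1}\\
&\tn{[\Phi_1\Gamma]-[\Gamma]-2[S]}\le\varepsilon.\label{f2}
\end{align}
\end{lem}

\begin{proof}
Take an orthonormal frame in which $e_2$ is normal to $S$ and $e_1,e_3$ are parallel to its sides, with $e_3$ having rationally independent coordinates. We use coordinates $(x',z)=(x_1,x_2,z)$ in this frame. We will choose $\kappa$ small, $\sigma$ small, $\Lambda$ large and $\ell$ small, in this order. The symbols $O(\ell)$ and $o(1)$ refer to $\ell\to0$ with everything else fixed.

\emph{Step 1: Tiles.} By \eqref{cont}, we may translate $S$ slightly along $e_2$ and assume that $\Ha(S\cap\Gamma)=0$. Let $0<\kappa<1/2$, and divide $S$ into congruent squares of side $2(1+\kappa)\sigma$. To each center $p$ attach the cube and the rectangle
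\[
K=p+[-\sigma,\sigma]^3,\qquad Q=p+\{|x_1|\le(1-\kappa)^2\sigma,\ x_2=0,\ |z|\le(1-\kappa)\sigma\}.
\]
Keep only the centers $p_1,\dots,p_m$ whose cubes miss $\Gamma$. These cubes are disjoint, and $4m\sigma^2\le\Ha(S)$. Since $S\cap\Gamma$ is a compact null set, $\Ha(S\setminus\bigcup Q_i)\le C\kappa$ for small $\sigma$.

Now move the centers slightly, together with their cubes and rectangles, so that the lines $p_i+\mathbb Re_3$ in $\T$ are pairwise disjoint and meet $\Gamma$ only transversally. This is possible by Sard's theorem and because each line has zero volume. For small displacements the cubes remain disjoint from each other and from $\Gamma$. By \eqref{tv} and \eqref{cont},
\begin{equation}\label{tiles}
\tn{[S]-\textstyle\sum_i[Q_i]}\le C\kappa .
\end{equation}

\emph{Step 2: Fingers.} We describe the construction for one center, which we take as the origin, and omit its index. The half-line $\{x'=0,\ z<0\}$ is dense in $\T$, so it meets $\Gamma$. Let the first intersection be at $z=-L$, where $L>\sigma$. For some $d_0>0$, the segment
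\[
\{x'=0,\ -L-d_0\le z\le\sigma\}
\]
meets $\Gamma$ only there. The $m$ segments are embedded and disjoint, and so are the tubes $|x'|<\ell$ around them when $\ell$ is small. In each tube, $\Gamma$ is a graph $z=-L+g(x')$ with $g(0)=0$.

Fix a smooth $\zeta_1:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,-2]$, vanishes on $[-1,\infty)$ and has $\zeta_1'<0$ in between. Fix also a nonzero radial bump $\zeta_2\ge0$ supported in $\{1/2<|y|<1\}\subset\mathbb R^2$. For $\Lambda\ge1$ put
\[
\zeta(y)=\zeta_1(\Lambda^{-1}\log|y|)-c_\Lambda\zeta_2(y),
\]
with $c_\Lambda$ chosen so that $\int\zeta\,dy=0$. Then $c_\Lambda\le Ce^{-2\Lambda}$ and $\|\nabla\zeta\|_{L^2}^2\le C/\Lambda$. Since $\zeta$ is radial with zero mean, $\zeta=\dv Z$ for a smooth radial field $Z$ supported in the unit disc.

Let $H=L+(1-\kappa/4)\sigma$. Choose $\omega\in C_c^\infty(-L-d_0,\sigma)$ equal to $1$ on $[-L-d_0/2,(1-\kappa/8)\sigma]$. The first building block is
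\begin{equation}\label{W}
W(x',z)=H\big(-\ell\,\omega'(z)Z(x'/\ell),\ \omega(z)\zeta(x'/\ell)\big).
\end{equation}
It is divergence free, has zero mean and is supported in the tube. Moreover,
\begin{equation}\label{West}
\|W\|_{H^1}\le H\|\omega\|_{L^2}\|\nabla\zeta\|_{L^2}+O(\ell).
\end{equation}
For large $\Lambda$ and small $\ell$, the particles starting on $\Gamma$ stay in the region where $\omega=1$ for flow times $\theta\in[0,1]$. The interface in the tube is then the graph
\begin{equation}\label{finger}
z=-L+g(x')+\theta H\zeta(x'/\ell),\qquad|x'|<\ell,
\end{equation}
which has area $O(\ell)$. We run these flows simultaneously in all tubes up to $\theta=1$.

Let $I_0=\{|z|\le(1-\kappa/2)\sigma\}$. For $z\in I_0$, the number $(z+L)/H$ stays in a compact subset of $(0,1)$. At these levels the radial derivative of $\zeta$ does not vanish. By the implicit function theorem, the part of the final finger with $z\in I_0$ is
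\begin{equation}\label{cross}
x'=a_0(z)\,k_\ell(z,\alpha)(\cos\alpha,\sin\alpha),\qquad a_0(z)=\ell\varrho(z).
\end{equation}
Here $\varrho>0$ is smooth and independent of $\ell$, and $k_\ell\to1$ in $C^\infty$.

\emph{Step 3: Flattening.} Fix a smooth $\beta$ supported in $(-1+\kappa/2,1-\kappa/2)$, with $0\le\beta\le1-\kappa$ and $\beta=1-\kappa$ on $[-1+\kappa,1-\kappa]$. Fix a smooth divergence free planar field $G$ with $G(y)=(y_1,-y_2)$ for $|y|\le1+\kappa/2$ and $G=0$ for $|y|\ge1+\kappa$. For $z\in I_0$ and $\theta\in[0,1]$ put
\[
b(z)=\sigma\beta(z/\sigma),\qquad a(\theta,z)=a_0(z)+\theta b(z).
\]
The second building block, extended by zero, is
\begin{equation}\label{E}
E_\theta(x',z)=b(z)\big(G(x'/a(\theta,z)),\,0\big).
\end{equation}
It is divergence free with zero mean. For small $\ell$ it is supported in the interior of the cube $K$, and $a\le\sigma$, $|\partial_za|\le C_\kappa$. On its support $|x'|\le2a$, and
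\begin{equation}\label{Ept}
|E_\theta|\le C_\kappa\sigma,\qquad|\nabla E_\theta|\le C_\kappa\sigma/a,\qquad|\partial_\theta E_\theta|\le C_\kappa\sigma^2/a .
\end{equation}
Thus $\|E_\theta\|_{H^1}^2+\|\partial_\theta E_\theta\|_{L^1}\le C_\kappa\sigma^3$. The cubes are disjoint and $m\le\sigma^{-2}$, so
\begin{equation}\label{Eest}
\Big\|\sum_iE_{\theta,i}\Big\|_{H^1}^2+\Big\|\sum_i\partial_\theta E_{\theta,i}\Big\|_{L^1}\le C_\kappa\sigma .
\end{equation}
The constant depends only on $\kappa$, however thin the fingers are.

The isotopy consists of the flow of $\sum_iW_i$ followed by that of $\sum_iE_{\theta,i}$. In each stage we use a fixed monotone reparametrization $\theta(s)$ that is constant near the ends of the stage. The supports have total volume at most $2\sigma+O(\ell^2)$. By \eqref{Eest} and \eqref{West}, the size is at most $\varepsilon$ when the parameters are chosen in the stated order.

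\emph{Step 4: The new interface.} The part of $\Gamma$ outside the tubes never moves, because the cubes miss $\Gamma$. It remains to follow the fingers during the flattening.

The segments of Step 2 meet a given cube $K$ in its axis and in finitely many other segments parallel to the axis. So all pieces of fingers in $K$, apart from the one around the axis, start in $\{|x'|\ge d\}$ for some $d>0$ independent of $\ell$. The flow of $E_\theta$ preserves $z$, and $a$ is nondecreasing in $\theta$. A particle of such a piece is at rest outside the support of $E_\theta$ while $a<d/2$. Afterwards \eqref{Ept} gives $|\nabla E_\theta|\le C_\kappa\sigma/d$ along its path. The differential of the flow on these pieces is therefore bounded independently of $\ell$, and their area remains $O(\ell)$.

The piece \eqref{cross} stays in the region where $E_\theta=(\partial_\theta a/a)(x_1,-x_2,0)$. At flow time $\theta$ it is parametrized by
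\begin{equation}\label{param}
x_1=a\,k_\ell\cos\alpha,\qquad x_2=\frac{a_0^2}{a}\,k_\ell\sin\alpha,\qquad z\in I_0 .
\end{equation}
We have $a\ge a_0$, $|a_0|+|a_0'|=O(\ell)$ and $|\partial_za|\le C_\kappa$. Hence, uniformly in $(\theta,z,\alpha)$,
\[
\partial_\alpha x_2=O(\ell),\qquad\partial_zx_1=O(1),\qquad\partial_\alpha x_1=O(a),\qquad a\,\partial_zx_2=O(\ell).
\]
The area element of \eqref{param} is therefore
\[
\Big[(\partial_\alpha x_1)^2+(\partial_\alpha x_2)^2+(\partial_\alpha x_1\,\partial_zx_2-\partial_\alpha x_2\,\partial_zx_1)^2\Big]^{1/2}
=\theta\,b(z)|\sin\alpha|+o(1).
\]
So this piece has area at most $8\sigma^2+o(1)$. Since $8m\sigma^2\le2\Ha(S)$, we obtain \eqref{f1}.

Finally let $\theta=1$. The parameter set $\{|z|\le(1-\kappa)\sigma,\ |\cos\alpha|\le1-\kappa\}$ consists of two rectangles. On each of them, \eqref{param} converges in $C^2$ to the embedding
\[
(z,\alpha)\mapsto((1-\kappa)\sigma\cos\alpha,\,0,\,z),
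\]
whose image is $Q$. The rest of \eqref{param} has area at most $8\sigma^2-2\Ha(Q)+o(1)\le C\kappa\sigma^2+o(1)$. By \eqref{tv} and \eqref{cont},
\[
\tn{[\Phi_1\Gamma]-[\Gamma]-2\textstyle\sum_i[Q_i]}\le C\kappa+o(1),
\]
with an absolute constant $C$. Together with \eqref{tiles} this proves \eqref{f2}.
\end{proof}

\section{The Perturbation}\label{pert}

We begin the proof of Proposition \ref{iter}, with $M=2M_0$ and $\eta=\varepsilon/13$. The endpoint values will be preserved, so we may subdivide $I$. We thus assume that $(u,\Omega)$ is smooth and that, with $f$ the residual at the left endpoint of $I$,
\begin{equation}\label{freeze}
\|f\|_*\le\delta,\qquad\|r(t)-f\|_*\le\eta\quad\text{on }I.
\end{equation}

\subsection{The Fast Cycle}

In the next lemma it is essential that $U$ is chosen before $\Gamma$ and $\varepsilon'$.

\begin{lem}\label{cycle}
There is a step function $U(s)$ on $[0,1]$, whose values are finite sums of terms $2[S]$ with $S$ admissible, such that
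\begin{equation}\label{c0}
U(1-s)=U(s),\qquad\Big\|f-\int_0^1F(U(s))\,ds\Big\|_*\le2\eta,
\end{equation}
and such that the following holds. For every boundary $\Gamma$ of a smooth set and every $\varepsilon'>0$, there is an isotopy of size at most $\varepsilon'$ with $\Phi_1=\id$ and, for all $s$,
\begin{align}
&\Ha(\Phi_s\Gamma\triangle\Gamma)\le M_0\delta+3\eta,\label{c1}\\
&\tn{[\Phi_s\Gamma]-[\Gamma]-U(s)}\le5\eta.\label{c2}
\end{align}
\end{lem}

\begin{proof}
Take the lists of Lemma \ref{geom}, and divide $[0,1/2]$ into $m$ equal intervals. At the beginning of the $i$-th interval, reserve consecutive short windows for creating the squares of $\mathcal S_i$, one at a time. At its end, reserve windows for removing them in the reverse order. Let $U(s)$ be the sum of $2[S]$ over the squares whose creation is complete and whose removal has not begun. Extend $U$ to $[1/2,1]$ by reflection. If the windows are short enough, \eqref{c0} holds. We fix them accordingly.

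Given $\Gamma$, apply Lemma \ref{film} with tolerance $\varepsilon''$ in each creation window, to the interface present at the start of that window. Rescale the isotopy to the length of the window. In the corresponding removal window run the same isotopy backwards, and outside the windows stay at rest. Then $\Phi_s=\id$ at the end of each of the $m$ intervals. Put $\Phi_s=\Phi_{1-s}$ for $s\ge1/2$.

The number and lengths of the windows are fixed, so the size tends to zero with $\varepsilon''$. Summing \eqref{f1} over one list gives \eqref{c1} for small $\varepsilon''$. In \eqref{c2}, each completed square contributes at most $\varepsilon''$, by \eqref{f2}. At most one square is incomplete at any time. It contributes at most $2(2\rho^2+\varepsilon'')\le4\eta+2\varepsilon''$, by \eqref{tv} and \eqref{f1}.
\end{proof}

\subsection{Temporal Corrector}

The function $F(U(s))$ takes finitely many values, each a measure with zero mean. Mollify these values and apply $\mathbb P$. By Lemma \ref{norm}, this gives a step function $\gamma(s)=\gamma(1-s)$, whose values are smooth divergence free fields with zero mean, such that
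\begin{equation}\label{gamma}
\|\gamma(s)-F(U(s))\|_*\le\eta,\qquad\|f-\bar\gamma\|_*\le3\eta,\qquad\text{where }\bar\gamma=\int_0^1\gamma\,ds .
\end{equation}
Define
\[
\xi(s)=\int_0^s(s-s')\big(\gamma(s')-\bar\gamma\big)\,ds' .
\]
This function is $C^1$ and piecewise quadratic, with values in a finite-dimensional space of smooth fields. Both $\xi$ and $\xi'$ vanish at $s=0$ and at $s=1$; for $\xi(1)$ we use the symmetry of $\gamma$.

Divide $I$ into slots $[t_k,t_k+\tau]$ of equal length, and write $s=(t-t_k)/\tau$ on each slot. Let $(u',\Omega')$ be the pair \eqref{conj} defined by $\Psi_t=\exp(\tau^2\xi(s))$, and put $\Gamma'=\partial\Omega'$. This pair equals $(u,\Omega)$ at the ends of every slot.

The map $\exp$ is smooth on the finite-dimensional space above. So in every spatial $C^j$ norm, uniformly in $t$,
\[
\Psi_t=\id+O(\tau^2),\qquad\partial_t\Psi_t=O(\tau),\qquad\partial_t^2\Psi_t=\gamma(s)-\bar\gamma+O(\tau^2).
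\]
Consequently, in the same norms,
\begin{equation}\label{uprime}
u'=u+O(\tau),\qquad\partial_tu'=\partial_tu+\gamma(s)-\bar\gamma+O(\tau).
\end{equation}
Write the residual of $(u',\Omega')$ as
\begin{equation}\label{rprime}
r'=r+\gamma(s)-\bar\gamma+r_{corr}.
\end{equation}
As $\tau\to0$, the convective and viscous stresses of $(u',\Omega')$ converge in $L^1$ to those of $(u,\Omega)$. The capillary forces converge by Lemma \ref{norm}(iii). Hence $\|r_{corr}\|_*\to0$ uniformly in $t$.

On the $k$-th slot, let $Y_t$ be the flow of $u'$ with $Y_{t_k}=\id$. By \eqref{uprime}, $Y_t=\id+O(\tau)$ in $C^2$. Since $U$ involves finitely many squares, we can fix $\tau$ so small that, throughout $I$,
\begin{gather}
\|u'-u\|_{H^1}+|\Omega'\triangle\Omega|\le\eta,\qquad\Ha(\Gamma')\le\Ha(\partial\Omega)+\eta,\label{t1}\\
\|r_{corr}\|_*\le\eta,\qquad Y_t\in\mathcal X,\qquad\|F_{Y_t}(U(s))-F(U(s))\|_*\le\eta.\label{t2}
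\end{gather}

\subsection{The Principal Part of the Perturbation}

For each slot, apply Lemma \ref{cycle} to $\Gamma_k=\Gamma'(t_k)$, with $\varepsilon'$ still to be chosen. Let $\Phi_s$ be the resulting isotopy and $w_s$ its velocity. On that slot define
\begin{equation}\label{new}
\tilde\Omega(t)=Y_t\Phi_s\Omega'(t_k),\qquad\tilde u=u'+w^p,\qquad w^p=\tau^{-1}(Y_t)_*w_s .
\end{equation}
The flow of $\tilde u$ is $Y_t\circ\Phi_s$, and $w^p$ is divergence free with zero mean. Near the ends of the slot, $w^p=0$ and $\Phi_s=\id$. Therefore $(\tilde u,\tilde\Omega)$ is a pair on $I$ with the required endpoint values.

\subsection{Verification of Inductive Estimates for the Perturbation}

Differentiating \eqref{new} gives
\[
\partial_tw^p=\tau^{-2}(Y_t)_*\partial_sw_s-u'\cdot\nabla w^p+w^p\cdot\nabla u' .
\]
The map $Y_t$ preserves volume, and $\Phi_s$ is the identity outside a set of volume at most $\varepsilon'$. Hence
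\begin{equation}\label{wp}
\|w^p\|_{H^1}+\|\partial_tw^p\|_{L^1}+|\tilde\Omega\triangle\Omega'|\le C'\varepsilon',
\end{equation}
where $C'$ depends on $u'$ and $\tau$ but not on $\varepsilon'$. With \eqref{t1}, this gives \eqref{it1} for small $\varepsilon'$.

Since $Y_t\in\mathcal X$ and $\Gamma'(t)=Y_t\Gamma_k$, the bounds \eqref{c1} and \eqref{t1} give
\[
\Ha(\partial\tilde\Omega(t))\le\Ha(\Gamma'(t))+2\Ha(\Phi_s\Gamma_k\triangle\Gamma_k)\le\Ha(\partial\Omega(t))+2M_0\delta+7\eta .
\]
This proves \eqref{it2}.

\section{The Estimate of Stresses}\label{stress}

\subsection{Decomposition of the Residual}

By \eqref{res}, \eqref{rprime} and \eqref{new}, we have $\tilde r=r_{lin}+r_{corr}+r_{osc}$, where
\begin{align*}
r_{lin}&=\partial_tw^p+\dv\big(u'\otimes w^p+w^p\otimes u'+w^p\otimes w^p\big)
-2\dv\big(\nu(1_{\tilde\Omega})Dw^p+(\nu(1_{\tilde\Omega})-\nu(1_{\Omega'}))Du'\big),\\
r_{osc}&=r+\gamma(s)-\bar\gamma-F_{Y_t}\big([\Phi_s\Gamma_k]-[\Gamma_k]\big).
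\end{align*}

\subsection{Linear and Corrector Errors}

The tensors in $r_{lin}$ are symmetric, and $u'$ is fixed and smooth in space. Lemma \ref{norm}(i) and \eqref{wp} therefore give $\|r_{lin}\|_*\le\eta$ for small $\varepsilon'$. We have $\|r_{corr}\|_*\le\eta$ by \eqref{t2}.

\subsection{Oscillation Error}

We split
\begin{align*}
r_{osc}={}&(r-f)+(f-\bar\gamma)+\big(\gamma(s)-F(U(s))\big)+\big(F(U(s))-F_{Y_t}(U(s))\big)\\
&-F_{Y_t}\big([\Phi_s\Gamma_k]-[\Gamma_k]-U(s)\big).
\end{align*}
By \eqref{freeze}, \eqref{gamma}, \eqref{t2} and \eqref{c2}, the five terms are bounded by $\eta$, $3\eta$, $\eta$, $\eta$ and $5\eta$. Altogether $\|\tilde r\|_*\le13\eta=\varepsilon$. This is \eqref{it3}, and Proposition \ref{iter} is proved.

\section{The Starting Pair}\label{start}

It remains to prove Proposition \ref{startprop}. A fixed frequency truncation is not enough, since the interface could develop curvature at the truncation scale. We add a nonlinear viscous stress of Ladyzhenskaya type, normalized so that it is small in $L^1$ and yet controls $\int\|Du\|_{L^\infty}dt$. Each time this integral has grown by a small fixed amount, we raise the truncation frequency far above the curvature of the current interface. The energy bound allows only finitely many such restarts.

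Let $\lambda\in(0,1)$ be small. In this section $C$ depends only on $\mathcal E(0)$ and $\nu_\pm$, and $\|\cdot\|$ is the $L^2$ norm. Put $\nu_0=\min(\nu_+,\nu_-)$. Choose a smooth $\mu_0$ with
\[
\nu(1_{\Omega_0})-\nu_0\le\mu_0\le|\nu_+-\nu_-|,\qquad\|\mu_0+\nu_0-\nu(1_{\Omega_0})\|\le\lambda .
\]
Let $\mu(t)$ be transported from $\mu_0$ by the velocity constructed below. The same inequalities then hold for $\mu(t)$ and $\Omega(t)$. If $\nu_+=\nu_-$, then $\mu\equiv0$.

\subsection{The Truncated System}

We first pass to a trigonometric polynomial. Mollify the measure $F(\partial\Omega_0)-\dv(v_0\otimes v_0-2\nu(1_{\Omega_0})Dv_0)$ and apply $\mathbb P$. This gives a smooth field $v_1$ of zero mean such that the pair with velocity $v_0+tv_1$ has $\|r(0)\|_*<\lambda$. On a short interval $[0,t_1]$ we then have
\begin{equation}\label{first}
\|r(t)\|_*<\lambda,\qquad\mathcal E(t)+\mathcal D(0,t)<\mathcal E(0)+\lambda .
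\end{equation}
These inequalities survive a small smooth change of $v_1$. Replacing $v_0+t_1v_1$ by a high Fourier truncation, we may assume that it is a trigonometric polynomial.

Let $K\ge0$ be a radial Schwartz function on $\mathbb R^3$ with integral one, such that $\hat K\ge0$ is supported in the unit ball. For instance, $\hat K$ can be a normalized convolution of a radial bump with itself. Let $J$ be the multiplier $\hat K(k/N)$ on $\T$. Let $V_N$ be the space of real divergence free trigonometric polynomials with frequencies in $\{k:\hat K(k/N)>0\}$. On $V_N$ put $\|u\|_J^2=\langle J^{-1}u,u\rangle\ge\|u\|^2$. The operator $J$ is a contraction on $L^1$, and
\begin{align}
&\|(1-J)A\|_{L^1}\le CN^{-1}\|\nabla A\|_{L^1},\label{J1}\\
&\|(1-J)f\|_*\le CN^{-1}|f|(\T),\label{J2}\\
&\|\nabla^2u\|_{L^\infty}\le CN\|Du\|_{L^\infty}\qquad(u\in V_N).\label{J3}
\end{align}
The first bound is standard. For the second, write $\varphi=2\Delta^{-1}\dv D\varphi$ for $\varphi\in\mathcal T$. The symbol $(1-\hat K(y))y/|y|^2$ is smooth, because $\hat K$ is radial, and it is homogeneous of degree $-1$ for $|y|\ge1$. Its kernel is thus integrable, and $\|(1-J)\varphi\|_{L^\infty}\le C/N$. The third bound follows from Bernstein's inequality and the identity $\partial_j\partial_ku_i=\partial_j(Du)_{ik}+\partial_k(Du)_{ij}-\partial_i(Du)_{jk}$.

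Suppose that the pair has been built up to a time $t_j$, $j\ge1$, and that $u(t_j)$ is a trigonometric polynomial. We write $C_j$ for constants that may depend on $\lambda$ and on the state at time $t_j$, but not on $N$. Take $N=N_j$ so large that
\begin{equation}\label{restart}
u(t_j)\in V_N,\qquad\|u(t_j)\|_J^2\le\|u(t_j)\|^2+2^{-j}\lambda,\qquad\|\nabla u(t_j)\|_J\le C_j .
\end{equation}
Further largeness conditions on $N$ appear below. Since $V_N$ is finite-dimensional, there is an even integer $p\ge2$ with $\|Du\|_{L^\infty}\le2\|Du\|_{L^p}$ on $V_N$. Define
\[
A=\lambda\,\Theta^{1-p}|Du|^{p-2}Du,\qquad\Theta=\big(e^{-pt}+\|Du\|_{L^p}^p\big)^{1/p}.
\]
H\"older's inequality and $\Theta\ge e^{-t}$ give
\begin{equation}\label{A}
\|A\|_{L^1}\le\lambda,\qquad\int A:Du\,dx\ge\lambda\max\Big\{0,\ \frac12\|Du\|_{L^\infty}-e^{-t}\Big\}.
\end{equation}
For $t\ge t_j$ we solve
\begin{equation}\label{gal}
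\left\{
\begin{aligned}
&\partial_tu-\nu_0\Delta u=J\mathbb P\big[\dv(2\mu Du-u\otimes u+A)+F(\Gamma)\big],\\
&\partial_tX=u\circ X,\qquad X(t_j)=\id,
\end{aligned}
\right.
\end{equation}
where $\Omega=X\Omega(t_j)$, $\Gamma=\partial\Omega$ and $\mu=\mu(t_j)\circ X^{-1}$.

Write the Fourier coefficients of $\mu Du$ and $F(\Gamma)$ as integrals in Lagrangian variables. Then \eqref{gal} is an ordinary differential equation with smooth right-hand side for $(u,X)$ in an open subset of $V_N\times C^1$. It has a local solution, $u$ is smooth in space and time, and the mean of $u$ is constant. Testing with $J^{-1}u$ gives
\begin{equation}\label{energy}
\frac d{dt}\Big(\frac12\|u\|_J^2+\Ha(\Gamma)\Big)+\nu_0\|\nabla u\|_J^2+\int2\mu|Du|^2dx+\int A:Du\,dx=0 .
\end{equation}
So $u$ is bounded in $V_N$, and the solution is global.

We use this solution up to the first time $t_{j+1}$ at which
\begin{equation}\label{stop}
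\int_{t_j}^{t_{j+1}}\|Du\|_{L^\infty}dt=\lambda^3,
\end{equation}
and then restart. If there is no such time, we put $t_{j+1}=\infty$.

We have $\|\nabla u\|^2=2\|Du\|^2$ and $\nu_0+\mu\ge\nu(1_\Omega)$. Summing \eqref{energy} over the steps and using \eqref{first} and \eqref{restart}, we obtain
\begin{equation}\label{energy2}
\mathcal E(t)+\mathcal D(0,t)+\int_{t_1}^t\!\!\int A:Du\,dx\,dt'\le\mathcal E(0)+2\lambda .
\end{equation}
By \eqref{A}, it follows that $\int_{t_1}^t\|Du\|_{L^\infty}dt'\le C/\lambda$. In view of \eqref{stop} there are at most $C\lambda^{-4}$ steps, and the last one extends to infinity. We have thus built a pair on $[0,\infty)$ with the required energy bound.

\subsection{The Residual}

Fix a step $[t_j,t_{j+1})$. The growth of the length of a tangent vector involves only the symmetric part of $\nabla u$. So $\nabla X$ and its inverse have operator norm at most $e^{\lambda^3}\le e$, and $\|\nabla\mu\|_{L^\infty}\le C_j$. For the same reason, and by \eqref{J3},
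\[
\partial_t|\nabla^2X|\le\|Du\|_{L^\infty}|\nabla^2X|+CN\|Du\|_{L^\infty}.
\]
Hence $\|\nabla^2X\|_{L^\infty}\le C\lambda^3N$, and the curvature of $\Gamma(t)$ is at most $C_j+C\lambda^3N$. The area of $\Gamma(t)$ is at most $C$. For large $N$ we conclude that
\begin{equation}\label{curv}
|F(\Gamma(t))|(\T)\le C\lambda^3N .
\end{equation}

Next we test \eqref{gal} with $-J^{-1}\Delta u$. The four terms on the right satisfy
\begin{align*}
\langle\dv A,-\Delta u\rangle&=-\sum_k\int\partial_kA:\partial_kDu\,dx\le0,\\
\langle\dv(2\mu Du),-\Delta u\rangle&\le C\|\nabla\mu\|_{L^\infty}\|\nabla u\|\|\Delta u\|\le\tfrac12\nu_0\|\Delta u\|^2+C_j\|\nabla u\|^2,\\
\langle\dv(u\otimes u),\Delta u\rangle&=-\sum_{k,l}\int(Du)_{kl}\,\partial_ku\cdot\partial_lu\,dx\le\|Du\|_{L^\infty}\|\nabla u\|^2,\\
\langle F(\Gamma),-\Delta u\rangle&\le C\lambda^3N^2\|Du\|_{L^\infty}.
\end{align*}
The first line uses the convexity of $|\cdot|^p$ and the fact that $\Theta$ does not depend on $x$. The second uses $\mu\ge0$. The last uses \eqref{curv} and \eqref{J3}. By \eqref{energy2} we have $\int\|\nabla u\|^2dt\le C$. Gronwall's inequality and \eqref{stop} therefore give, for large $N$,
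\begin{equation}\label{H1}
\sup_{[t_j,t_{j+1})}\|\nabla u\|^2+\int_{t_j}^{t_{j+1}}\|\Delta u\|^2dt\le C_j+C\lambda^6N^2\le C\lambda^6N^2 .
\end{equation}

Comparing \eqref{gal} with \eqref{res}, we find that, up to a gradient,
\begin{align*}
r={}&\dv JA+(1-J)\dv(u\otimes u)-(1-J)F(\Gamma)\\
&-(1-J)\dv(2\mu Du)+\dv\big(2(\mu+\nu_0-\nu(1_\Omega))Du\big).
\end{align*}
By \eqref{A}, \eqref{J1}, \eqref{J2}, \eqref{curv} and \eqref{H1}, the first line has seminorm at most
\[
\lambda+CN^{-1}\|u\|\|\nabla u\|+C\lambda^3\le C\lambda .
\]
Let $h(t)$ be the seminorm of the second line, and set $h=0$ on $[0,t_1)$. If $\nu_+=\nu_-$, then $h\equiv0$. In general,
\[
h\le CN^{-1}\|\Delta u\|+C_jN^{-1}\|\nabla u\|+2\lambda\|\nabla u\|\le CN^{-1}\|\Delta u\|+3\lambda\|\nabla u\|
\]
for large $N$. Using \eqref{H1} on each of the at most $C\lambda^{-4}$ steps, we get
\[
\int_0^\infty h^2\,dt\le C\lambda^{-4}\lambda^6+C\lambda^2\le C\lambda^2 .
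\]
Taking $\lambda$ small in terms of $\varepsilon$ proves Proposition \ref{startprop}.

\end{document}
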